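\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ci}{{\rm i}}
\newcommand{\rme}{{\rm e}}
\newcommand{\rmd}{{\rm d}}
\newcommand{\vep}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{Universality of quantum coherences in free fermion chains with dephasing noise}
\author{Claude}
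\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study free fermions on a chain of $N$ sites with on-site dephasing noise and particle reservoirs at the ends. For each realization of the noise, the state is described by a correlation matrix $G$. It has been conjectured that in long chains the off-diagonal entries of $G$ have the correlations of the quantum symmetric simple exclusion process. We prove this at every fixed noise strength, for all real, bounded, stationary ergodic Hamiltonians of finite range with nondegenerate nearest neighbor hopping. In the steady state, $N^{n-1}\E[G_{x_1x_2}\cdots G_{x_nx_1}]$ converges at macroscopically distinct points to the predicted free cumulant of indicator functions. The entanglement spectrum is self-averaging and universal, and the mutual information obeys a volume law. We also derive the universal evolution of the coherences on the diffusive time scale. The proof starts from a splitting of the dynamics into a damped local evolution and a renewal term, taken from the theory of harmonic chains with velocity flips.
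\end{abstract}

\section{Introduction}

The fluctuations of density and current in a diffusive conductor are expected to depend on the microscopic dynamics only through two transport coefficients \cite{MFT}. A quantum conductor has further degrees of freedom, the \emph{coherences} $G_{xy}=\langle c_y^*c_x\rangle$ between different sites. When noninteracting fermions carry a current through a noisy chain of length $N$, the coherences between distant sites are random and of size $N^{-1/2}$. They are lost when the state is averaged over the noise. Nevertheless, there are enough of them to make the mutual information between two parts of the chain proportional to $N$, as observed by Gullans and Huse \cite{GH}.

The model in which these effects can be computed is the \emph{quantum symmetric simple exclusion process} (QSSEP), whose hopping amplitudes are independent complex white noises. Its steady state between reservoirs of densities $\nu_L,\nu_R$ was solved by Bernard and Jin \cite{BJ19,BJ21}. If $n\ge2$ and $x_i/N\to\xi_i$, with distinct $\xi_i$, then
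\begin{align}\label{eq:qssep}
N^{n-1}\,\E[G_{x_1x_2}G_{x_2x_3}\cdots G_{x_nx_1}]\to(\nu_R-\nu_L)^n g_n(\xi_1,\ldots,\xi_n)\,.
\end{align}
Biane \cite{Biane} identified $g_n$ as the free cumulant of the indicator functions of the intervals $[0,\xi_i]$. The time evolution of these \emph{loop expectations} was derived in \cite{HB}, and the entanglement spectrum in \cite{BH}. For $n\ge4$ the function $g_n$ depends on the cyclic order of its arguments. It therefore carries more information than the density correlations, which involve only sums over all cyclic orders.

Much of the interest in the QSSEP comes from the conjecture that it is universal: the coherences of other noisy diffusive chains of free fermions should obey the same laws \cite{B21,HB,CRD}. The standard test case is the XX chain with dephasing, where the hopping is deterministic and the noise is a fluctuating on-site potential. At fixed length, this model reduces to the QSSEP when the noise strength $\gamma$ tends to infinity \cite{BBJ}. Costa, Ribeiro and De Luca \cite{CRD} argued that a long chain behaves in the same way at every fixed $\gamma$. Their evidence consists of an expansion in $1/\gamma$ and of simulations of the loops with $n\le3$. Related numerical evidence for the Anderson model is given in \cite{HJ}, and the typicality of current fluctuations in the QSSEP is studied in \cite{ABJSW}. The noise-averaged state is better understood, see \cite{Zn} for the XX chain and \cite{FS} for diffusion in disordered lattices, but it does not determine the loops. To our knowledge, \eqref{eq:qssep} has not been proven at fixed $\gamma$ even for the XX chain. The difficulty is that a deterministic Hamiltonian destroys the invariance of the law of $G$ under local phase rotations, and with it the closed equations for the loops.

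In the present work we prove \eqref{eq:qssep} for all $n$ and all $\gamma>0$. The Hamiltonian may have any finite range and may contain periodic, quasiperiodic or random static disorder. We also show that the normalized traces of products of $G$ and macroscopic test functions converge in probability to universal limits, both in the steady state and on the diffusive time scale. This determines the entanglement entropies to leading order. The statements are Theorems \ref{th:dyn} and \ref{th:ness} and Corollary \ref{th:ent}.

Our starting point is an idea used by Lukkarinen \cite{Luk} for harmonic chains with velocity flips. There a friction term is extracted from the noise and exponentiated together with the Hamiltonian evolution. The resulting local dynamics decay exponentially, and the rest of the noise sees only the kinetic temperatures, which then satisfy a closed renewal equation. Dephasing can be split in the same manner. We use the splitting to attach to each test function a matrix which is conserved on average up to terms of order $N^{-2}$. Traces in which these matrices alternate with copies of $G$ are slow variables, and their evolution equations close by an $\ell^2$ estimate for two replicas of the system.

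Several other ingredients have a history. The time-integrated renewal kernel is an analogue of the doubly stochastic matrix in \cite{BLL}. The two-replica bound plays the role of the one-block and two-block estimates of \cite{GPV}; second moments are also used in \cite{KOS} to prove a law of large numbers for the velocity flip model. Our heat kernel bounds follow the methods of Nash and Davies \cite{Davies}, in the hypocoercive form of \cite{BDMMS}. The stationary solution is a noncommutative version of the one found by Derrida, Lebowitz and Speer \cite{DLS}, whose relation to the QSSEP is explained in \cite{BBBH}.

The results have limitations. They are one-dimensional, they require a real Hamiltonian, and they come without a rate of convergence. The pointwise limit \eqref{eq:qssep} is proven in the steady state and at macroscopically distinct points only.

Sec.~\ref{sec:model} defines the model and the limit objects, and Sec.~\ref{sec:split} describes the splitting. The main results are stated in Sec.~\ref{sec:main} and proven there, except for \eqref{eq:qssep}, which is the subject of Sec.~\ref{sec:loops}. Extensions are discussed in Sec.~\ref{sec:outlook}. Appendix \ref{app:hom} contains the homogenization of the renewal kernel, and Appendix \ref{app:stat} the solution of the stationary equations.

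\section{Fermion chain with dephasing noise}\label{sec:model}

Let $\Lambda_N:=\{1,\ldots,N\}$, let $e_x$ be the standard basis of $\mathbb C^{\Lambda_N}$, and set $P_x:=e_xe_x^*$. The operator, trace and Hilbert--Schmidt norms of a matrix $K$ are $\norm K$, $\norm K_1$ and $\norm K_2$. Its diagonal and off-diagonal parts are $K^{\rm d}$ and $K^{\rm o}$, and $y_x(K):=K^{\rm o}e_x$. A function $f$ on $[0,1]$ also stands for the diagonal matrix with entries $f(x/N)$. Conversely, a sequence $(u_x)_{x\in\Lambda_N}$ is identified with the step function $\xi\mapsto u_{\lceil N\xi\rceil}$.

\begin{assumption}\label{th:ass}
The parameters satisfy $\gamma,b_L,b_R>0$ and $\nu_L,\nu_R\in[0,1]$. The matrix $h=(h_{xy})_{x,y\in\Z}$ is real and symmetric, possibly random, and there are constants $r_h,h_0>0$ such that:
\begin{enumerate}
\item \emph{(locality)} $|h_{xy}|\le1/h_0$, and $h_{xy}=0$ for $|x-y|>r_h$.
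\item \emph{(nondegeneracy)} $|h_{x,x+1}|\ge h_0$ for all $x$.
\item \emph{(ergodicity)} The law of $h$ is invariant and ergodic under translations.
\end{enumerate}
\end{assumption}
The XX chain has $h_{x,x\pm1}=-1$, and any bounded ergodic potential may be added to it. We fix a realization of $h$ in the set of full measure given by Lemma \ref{th:corr}, and write $h$ also for its restriction to $\Lambda_N$. Expectations refer only to the noise and the initial data. Constants $C,c,\eta>0$ may change from line to line, but never depend on $N$.

Each site carries a potential $\sqrt\gamma\,\dot B_x$, where the $B_x$ are independent standard Brownian motions. The sites $1$ and $N$ exchange particles with Lindblad reservoirs of densities $\nu_L,\nu_R$, at rates $b_L,b_R$. Set $\Gamma:=b_LP_1+b_RP_N$ and $\Gamma_+:=b_L\nu_LP_1+b_R\nu_RP_N$. Given the noise, a gauge invariant quasi-free state remains of this form, and its correlation matrix $0\le G\le1$ solves the It\^o equation
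\begin{align}\label{eq:sde}
\rmd G=\bigl(-\ci[h,G]-\gamma G^{\rm o}-\tfrac12\{\Gamma,G\}+\Gamma_+\bigr)\rmd t-\ci\sqrt\gamma\sum_x[P_x,G]\,\rmd B_x\,,
\end{align}
see for instance \cite{CRD}. We take \eqref{eq:sde} as the definition of the model. Initial data are always independent of the noise.

Let $V_s$ solve $\rmd V=-(\ci h+\frac\gamma2+\frac\Gamma2)V\rmd s-\ci\sqrt\gamma\sum_xP_xV\rmd B_x$ with $V_0=1$. Since $\rmd(V^*V)=-V^*\Gamma V\rmd s$, it is a contraction. Variation of constants and $0\le\Gamma_+\le\Gamma$ give
\begin{align}\label{eq:flow}
G(t+s)=VG(t)V^*+J\,,\qquad 0\le J\le1-VV^*\,,
\end{align}
where $V$ is independent of $G(t)$ and has the law of $V_s$. Observables evolve on average by
\begin{align}\label{eq:L}
\cT_sK:=\E[V_s^*KV_s]=\rme^{s\cL}K\,,\qquad \cL K=\ci[h,K]-\gamma K^{\rm o}-\tfrac12\{\Gamma,K\}\,.
\end{align}
This semigroup preserves positivity, and on Hermitian matrices it contracts the operator and trace norms. Its Hilbert--Schmidt adjoint is obtained by changing $h$ to $-h$, that is, by complex conjugation. The proof of Lemma \ref{th:heat} shows that $\cT_s\to0$ as $s\to\infty$. Hence, by compactness and \eqref{eq:flow}, there is exactly one stationary law, the \emph{steady state}. By linearity, the stationary $G$ has the law of $\nu_L+(\nu_R-\nu_L)G^0$, where $G^0$ is stationary for $(\nu_L,\nu_R)=(0,1)$.

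A \emph{test function} is a bounded real function on $[0,1]$ with finitely many discontinuities. For test functions $f_i$ we define
\begin{align}\label{eq:Z}
Z_n(G;f):=\frac1N\Tr(f_1Gf_2G\cdots f_nG)\,,\qquad |Z_n(G;f)|\le\frac1N\norm{f_1}_1\prod_{j\ge2}\norm{f_j}\,.
\end{align}
A \emph{macroscopic state} is a sequence $m=(m_n)_{n\ge1}$ of cyclically invariant multilinear forms on test functions with $|m_n(f)|\le\norm{f_1}_{L^1}\prod_{j\ge2}\sup|f_j|$. It can be written as
\[
m_n(f_1,\ldots,f_n)=\int_0^1\rmd\xi\,f_1\,w[f_2,\ldots,f_n]\,,
\]
with bounded densities $w[\cdots]$. We say that $G$ \emph{converges to} $m$ if $Z_n(G;f)\to m_n(f)$ in probability as $N\to\infty$, for all $n$ and $f$. It is enough to check this for the \emph{modes} $f_i=\sin(\pi k_i\xi)$, $k_i\ge1$. Indeed, the Fej\'er means of the sine series of a test function are uniformly bounded and converge in $L^1$, and \eqref{eq:Z} applies in every slot.

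The limit dynamics will be the following hierarchy, required to hold in time-integrated form for all modes:
\begin{align}\label{eq:hier}
\frac{\rmd}{\rmd t}m_n(f)=-\mu\,m_n(f)+S_n(f)\,,\qquad\mu:=\pi^2\sum_ik_i^2\,.
\end{align}
Here $S_1(f):=\nu_Lf_1'(0)-\nu_Rf_1'(1)$, and for $n\ge2$
\begin{align}\label{eq:source}
S_n(f):=2\sum_{i<j}\int_0^1\rmd\xi\,f_i'f_j'\,w[f_{i+1},\ldots,f_{j-1}]\,w[f_{j+1},\ldots,f_n,f_1,\ldots,f_{i-1}]\,.
\end{align}
The case $n=1$ is the heat equation with boundary values $\nu_L,\nu_R$. As $S_n$ involves only orders lower than $n$, each initial state has at most one solution. A hierarchy of this type, written for cumulants instead of moments, was obtained for the QSSEP in \cite{HB}.

To describe the stationary solution, take noncommuting indeterminates $X_i$ and set $\Theta(\xi):=\sum_if_i(\xi)X_i$. There is a unique formal power series $F(\xi)$ in the $X_i$ such that
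\begin{align}\label{eq:F}
F''=-F'aF'\,,\qquad a:=\Theta(1-F\Theta)^{-1}\,,\qquad F(0)=0\,,\quad F(1)=1\,.
\end{align}
In fact, its constant term is $\xi$, and every other coefficient solves a Dirichlet problem whose source involves only shorter words. Let $w^*[f_2,\ldots,f_n]$ be the coefficient of $X_2\cdots X_n$ in $F(1-\Theta F)^{-1}$, and set $m_n^*(f):=\int f_1w^*[f_2,\ldots,f_n]$. By its recursive construction, $m^*_n$ is continuous under bounded almost everywhere convergence of the $f_i$.

The functions $g_n$ in \eqref{eq:qssep} are defined recursively by
\begin{align}\label{eq:g}
\sum_{\pi\in{\rm NC}(n)}\ \prod_{B\in\pi}g_{|B|}\bigl((\xi_i)_{i\in B}\bigr)=\min(\xi_1,\ldots,\xi_n)\,.
\end{align}
The sum is over noncrossing partitions \cite{NS}, and the indices in each block are listed in increasing order. Each $g_n$ is continuous, and $g_2(\xi,\xi')=\min(\xi,\xi')-\xi\xi'$. The following facts are proven in Appendix \ref{app:stat}.

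\begin{lemma}\label{th:stat}
The forms $m_n^*$ are cyclically invariant and give a stationary solution of \eqref{eq:hier} for $(\nu_L,\nu_R)=(0,1)$. If $f_if_j=0$ for all $i\ne j$, then
\begin{align}\label{eq:disjoint}
m_n^*(f)=\int_{[0,1]^n}\rmd\xi\,g_n(\xi_1,\ldots,\xi_n)\prod_if_i(\xi_i)\,.
\end{align}
\end{lemma}

\section{Splitting of the dynamics}\label{sec:split}

Following \cite{Luk}, we write the noise term in \eqref{eq:L} as $-\gamma K+\gamma K^{\rm d}$ and include its first part in the local dynamics. These are then given by the symmetric matrices
\[
R_t:=\rme^{-t(\ci h+\gamma/2+\Gamma/2)}\,,\qquad |R_t(x,y)|\le\rme^{-\gamma t/4-\eta|x-y|}\,.
\]
The bound holds for small $\eta$, because conjugation by $\rme^{\eta|\,\cdot\,-y|}$ changes $h$ by $O(\eta)$ in norm. Duhamel's formula now reads
\[
\cT_tK=R_t^*KR_t+\gamma\int_0^t\rmd s\,R_s^*(\cT_{t-s}K)^{\rm d}R_s\,.
\]
Its diagonal is a closed renewal equation with the memory kernel $\gamma|R_s(x,y)|^2$. We need the time-independent solutions of this equation with sources.

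Add two vertices for the reservoirs, $\bar\Lambda_N:=\{0,\ldots,N+1\}$, with $e_0:=e_1$ and $e_{N+1}:=e_N$. Define the rates $r_0:=b_L$, $r_{N+1}:=b_R$, and $r_x:=\gamma$ for $x\in\Lambda_N$, so that $\sum_ir_iP_i=\gamma+\Gamma$. For $v\in\R^{\bar\Lambda_N}$ set
\begin{align}\label{eq:K}
K[v]:=\sum_{i\in\bar\Lambda_N}r_iv_i\int_0^\infty\rmd t\,R_t^*P_iR_t\,,\qquad \tilde p_{ij}:=r_ir_j\int_0^\infty\rmd t\,|\ip{e_i}{R_te_j}|^2\,.
\end{align}
Integrating the time derivative of the first integrand gives
\begin{align}\label{eq:lyap}
\ci[h,K[v]]-\tfrac12\{\gamma+\Gamma,K[v]\}=-\sum_ir_iv_iP_i\,,
\end{align}
and similarly $K[1]=1$. Thus the $\tilde p_{ij}$ are symmetric, exponentially decaying conductances with $\sum_j\tilde p_{ij}=r_i$. Their Laplacian is
\begin{align}\label{eq:lap}
(\Delta v)_i:=\sum_j\tilde p_{ij}(v_j-v_i)=r_i\bigl(\ip{e_i}{K[v]e_i}-v_i\bigr)\,.
\end{align}
Adding $\gamma K[v]^{\rm d}$ to \eqref{eq:lyap}, we obtain the exact identity
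\begin{align}\label{eq:LK}
\cL K[v]=\sum_{x\in\Lambda_N}(\Delta v)_xP_x-b_Lv_0P_1-b_Rv_{N+1}P_N\,.
\end{align}
With $\diag v:=\sum_{x\in\Lambda_N}v_xP_x$, the decay of $R_t$ and $K[1]=1$ also yield
\begin{align}\label{eq:Kloc}
|(K[v]-\diag v)_{xy}|\le C\sum_i\rme^{-\eta(|i-x|+|i-y|)}|v_i-v_x|\,.
\end{align}
The construction of slow observables is thereby reduced to a problem for a one-dimensional resistor network. It is solved in Appendix \ref{app:hom}, with the following result.

\begin{lemma}\label{th:corr}
There is a nonrandom $\kappa>0$ such that the following holds for almost every $h$. For each $N$ there is $\chi\in\R^{\bar\Lambda_N}$ with $\Delta\chi=0$ on $\Lambda_N$, $|\chi_{i+1}-\chi_i|\le C$, and $\max_i|\chi_i-i/\kappa|=o(N)$. For each smooth real $f$ with $f(0)=f(1)=0$ there are Hermitian matrices $K_f$ such that, as $N\to\infty$:
\begin{enumerate}
\item $\norm{K_f-f}\to0$ and $\norm{N^2\cL K_f-\kappa f''}\to0$.
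\item $|(K_f)_{xy}|\le CN^{-1}\rme^{-\eta|x-y|}$ for $x\ne y$, and $|K_fe_1|+|K_fe_N|\le C/N$.
\item $N\Tr(K_f\Gamma_+)\to\kappa(\nu_Lf'(0)-\nu_Rf'(1))$.
\item For two such functions $f,\tilde f$, the bounded step functions $N^2\gamma\ip{y_x(K_f)}{y_x(K_{\tilde f})}$ converge weakly to $\kappa f'\tilde f'$.
\end{enumerate}
\end{lemma}
For the XX chain, $\kappa=2/\gamma$. We next compute the evolution of traces. Suppose $K_1,\ldots,K_n$ are Hermitian, and write
\[
\dot K^x:=\ci[P_x,K]=\ci\bigl(e_xy_x(K)^*-y_x(K)e_x^*\bigr)\,.
\]
The noise at $x$ acts on $G$ by the rotations $G\mapsto\rme^{-\ci\theta P_x}G\rme^{\ci\theta P_x}$, with generator $\frac\gamma2\partial_\theta^2$. In $\Tr(K_1G\cdots K_nG)$ these rotations, as well as the terms with $h$ and $\Gamma$, can be moved onto the $K_i$. Hence the drift of this trace is
\begin{align}\label{eq:drift}
\sum_i\Tr(K_1G\cdots(\cL K_i)G\cdots K_nG)+\sum_i\Tr(K_1G\cdots K_i\Gamma_+\cdots K_nG)\nonumber\\
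{}+\gamma\sum_{i<j}\sum_x\Tr(\dot K_i^xW^{ij}\dot K_j^xW^{ji})\,.
\end{align}
In the second sum the $i$th copy of $G$ is replaced by $\Gamma_+$. In the third, $W^{ij}:=GK_{i+1}G\cdots K_{j-1}G$, with indices taken modulo $n$. The martingale part is
\begin{align}\label{eq:mart}
\sqrt\gamma\sum_x\sum_i\Tr(K_1G\cdots\dot K_i^xG\cdots K_nG)\,\rmd B_x\,.
\end{align}
Finally, with $y=y_x(K_i)$ and $\tilde y=y_x(K_j)$, we have for any matrices $W,W'$
\begin{align}\label{eq:cross}
\Tr(\dot K_i^xW\dot K_j^xW')={}&\ip y{W\tilde y}W'_{xx}+W_{xx}\ip{\tilde y}{W'y}\nonumber\\
&-\ip y{We_x}\ip{\tilde y}{W'e_x}-\ip{e_x}{W\tilde y}\ip{e_x}{W'y}\,.
\end{align}

\section{Universality of the correlation matrix}\label{sec:main}

We can now state the main results. Assumption \ref{th:ass} is in force throughout, and $\kappa$ is the constant in Lemma \ref{th:corr}.

\begin{theorem}\label{th:dyn}
Suppose that $G(0)$ converges to a macroscopic state $m(0)$. Then for every $t\ge0$ the matrix $G(tN^2/\kappa)$ converges to a macroscopic state $m(t)$, and $t\mapsto m(t)$ is the unique solution of \eqref{eq:hier} with this initial value.
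\end{theorem}

\begin{theorem}\label{th:ness}
Let $G$ be distributed according to the steady state.
\begin{enumerate}
\item If $(\nu_L,\nu_R)=(0,1)$, then $G$ converges to $m^*$.
\item Let $\nu_L,\nu_R$ be arbitrary and $n\ge2$. If $\xi_1,\ldots,\xi_n\in(0,1)$ are distinct and $x_i/N\to\xi_i$, then
\[
\lim_{N\to\infty}N^{n-1}\,\E[G_{x_1x_2}G_{x_2x_3}\cdots G_{x_nx_1}]=(\nu_R-\nu_L)^ng_n(\xi_1,\ldots,\xi_n)\,.
\]
\end{enumerate}
\end{theorem}

Thus the Hamiltonian and the noise strength affect the evolution only through the unit of time, and they leave no trace in the steady state. No local equilibrium is required of the initial data. For example, if $G(0)$ is diagonal with entries in $\{0,1\}$ which converge weakly to a profile $\rho_0$, then Theorem \ref{th:dyn} applies with $m_n(0;f)=\int\rho_0f_1\cdots f_n$.

For a finite union of intervals $A\subset[0,1]$, let $G_A$ be the block of $G$ on the sites with $x/N\in A$. The von Neumann entropy of this region is $\mathcal S(A):=\Tr\mathfrak s(G_A)$, where $\mathfrak s(\lambda):=-\lambda\ln\lambda-(1-\lambda)\ln(1-\lambda)$.

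\begin{corollary}\label{th:ent}
In the steady state, the empirical eigenvalue distribution of $G_A$ and the entropy density $\mathcal S(A)/N$ converge in probability to deterministic limits which depend only on $A,\nu_L,\nu_R$. The same holds in the setting of Theorem \ref{th:dyn}, with limits depending also on $t$ and $m(0)$. If $A$ and $A'$ are disjoint, then in the steady state
\[
\lim_{N\to\infty}\frac{\mathcal S(A)+\mathcal S(A')-\mathcal S(A\cup A')}N\ge4(\nu_R-\nu_L)^2\int_A\rmd\xi\int_{A'}\rmd\xi'\,g_2(\xi,\xi')\,.
\]
\end{corollary}
In particular, the mutual information of two intervals is extensive whenever $\nu_L\ne\nu_R$. As an illustration, take $A=[0,1]$ and $(\nu_L,\nu_R)=(0,1)$. For a scalar $\Theta=z$, \eqref{eq:F} is solved by $1-zF=(1-z)^\xi$. The limiting moments therefore have the generating function $\int_0^1(1-z)^{-\xi}\rmd\xi$. This corresponds to the eigenvalue density $[\lambda(1-\lambda)(\pi^2+\ln^2\frac{1-\lambda}\lambda)]^{-1}$ found for the QSSEP in \cite{BH}.

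We turn to the proofs. To close \eqref{eq:drift}, we must show that the matrices $W^{ij}$ look locally like multiples of the identity, with a slowly varying factor. We first do this for a matrix transported by $V_s$. Below, matrix entries with an index outside $\Lambda_N$ are set to zero.

\begin{lemma}\label{th:replica}
Let $W$ be a deterministic matrix with $\norm W\le1$, set $W_s:=V_sWV_s^*$, and suppose $\tau N^2\ge1$. Let $\av\cdot$ denote the average over the noise, over $s\in[0,\tau N^2]$ and over $y\in\Lambda_N$. Then for $1\le r\le\ell$
\begin{align*}
\av{|(W_s)_{y+r,y}|^2}&\le C\Bigl(\frac1\ell+\sqrt{\frac\ell{\tau N}}+\frac\ell N\Bigr)\,,\\
\av{|(W_s)_{y+r,y+r}-(W_s)_{yy}|^2}&\le2\av{|(W_s)_{y+1,y}|^2}+C\Bigl(\sqrt{\frac r{\tau N}}+\frac rN\Bigr)\,.
\end{align*}
\end{lemma}
\begin{proof}
Consider $U_s(a,b,c,d):=\E[(W_s)_{ab}\overline{(W_s)_{cd}}]$ as a vector in $\ell^2(\Lambda_N^4)$. Then $|U_0|=\norm W_2^2\le N$, and It\^o's formula gives
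\begin{align}\label{eq:U}
\partial_sU=-\ci\mathsf hU-\frac\gamma2|e_a-e_b-e_c+e_d|^2U-\frac12(\Gamma_{aa}+\Gamma_{bb}+\Gamma_{cc}+\Gamma_{dd})U\,.
\end{align}
Here $\mathsf h:=h^{(1)}-h^{(2)}-h^{(3)}+h^{(4)}$ is self-adjoint, with $h^{(k)}$ acting on the $k$th index. Call an index \emph{paired} if it is of the form $(x,x,y,y)$ or $(x,y,x,y)$, and split $U=U^{\rm p}+U^{\rm u}$ into its paired and unpaired parts. On unpaired indices $|e_a-e_b-e_c+e_d|^2\ge2$. Thus $\partial_s|U|^2\le-2\gamma|U^{\rm u}|^2$.

It follows that the time average $\bar U$ satisfies $|\bar U^{\rm u}|^2\le1/(2\gamma\tau)$. The time average of $\partial_sU$ has norm at most $2/(\tau N)\le2\tau^{-1/2}$. All operators in \eqref{eq:U} are bounded, and only $\mathsf h$ connects different indices. Hence the unpaired part of the averaged equation yields
\begin{align}\label{eq:hU}
|(\mathsf h\bar U^{\rm p})^{\rm u}|^2\le C/\tau\,.
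\end{align}

Set $\alpha(x,y):=\bar U(x,x,y,y)$ and $\beta(x,y):=\bar U(x,y,x,y)$. For $y<x<N$, and for $y<N$ in the last line, inspection of the paired neighbors of each index gives
\begin{align*}
(\mathsf h\bar U^{\rm p})(x+1,x,y,y)&=h_{x,x+1}\bigl(\alpha(x,y)-\alpha(x+1,y)\bigr)\,,\\
(\mathsf h\bar U^{\rm p})(x+1,y,x,y)&=h_{x,x+1}\bigl(\beta(x,y)-\beta(x+1,y)\bigr)\,,\\
(\mathsf h\bar U^{\rm p})(y+1,y,y,y)&=h_{y,y+1}\bigl(\alpha(y,y)-\alpha(y+1,y)-\beta(y+1,y)\bigr)\,.
\end{align*}
The indices on the left are unpaired and distinct. For fixed $y$, let $\epsilon_y^2$ be the sum of the squared moduli of all the brackets on the right. By \eqref{eq:hU} and nondegeneracy, $\sum_y\epsilon_y^2\le C/\tau$, and so $N^{-1}\sum_y\epsilon_y\le C(\tau N)^{-1/2}$.

We have $\beta\ge0$ and $\sum_x\beta(x,y)\le1$. If $y\le N-\ell$, one of $\beta(y+1,y),\ldots,\beta(y+\ell,y)$ is therefore at most $1/\ell$. By the Schwarz inequality, all of them are at most $1/\ell+\sqrt\ell\,\epsilon_y$. Averaging over $y$ proves the first bound.

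For the second, we use $\sum_y\alpha(y+r,y+r)\le\sum_y\alpha(y,y)$ to bound its left hand side by $2N^{-1}\sum_y|\alpha(y,y)-\alpha(y+r,y)|$. For $y\le N-r$ the summand is at most $\beta(y+1,y)+\sqrt r\,\epsilon_y$. The other $r$ summands are at most one.
\end{proof}

\begin{proposition}\label{th:local}
Let $f_2,\ldots,f_n$ be continuous, and set $W(t):=G(t)f_2G(t)\cdots f_nG(t)$, with arbitrary initial data. Fix $T>0$, and let $\av\cdot$ denote the expectation of the average over $t\in[0,TN^2]$ and $y\in\Lambda_N$. Then
\begin{align}
&\lim_{N\to\infty}\av{|W_{y+r,y}|^2}=0\quad\text{for each }r\ne0\,,\label{eq:oneblock}\\
&\lim_{\delta\to0}\limsup_{N\to\infty}\max_{1\le r\le\delta N}\av{|W_{y+r,y+r}-W_{yy}|^2}=0\,.\label{eq:twoblock}
\end{align}
\end{proposition}
\begin{proof}
We first claim that for every continuous $f$
\begin{align}\label{eq:commute}
\lim_{\tau\to0}\limsup_{N\to\infty}\sup_{s\le\tau N^2}\frac1N\E\norm{V_s^*fV_s-f}_2^2=0\,.
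\end{align}
If $f$ is smooth and vanishes at the endpoints, we may replace it by $K=K_f$. As $V_s$ is a contraction, item 1 of Lemma \ref{th:corr} gives
\[
\E\norm{V_s^*KV_s-K}_2^2\le2\Tr\bigl(K(K-\cT_sK)\bigr)\le2Ns\norm K\,\norm{\cL K}\le CN\tau\,.
\]
The general case follows by approximating $f$ in $L^2$.

The matrix $J$ in \eqref{eq:flow} satisfies
\[
\norm J_2^2\le\Tr J\le\Tr(1-V^*V)\le\sqrt N\norm{1-V^*V}_2\,,
\]
which is controlled by \eqref{eq:commute} with $f=1$. Insert \eqref{eq:flow} into $W(t+s)$, drop each $J$, and replace each $V^*f_iV$ by $f_i$. All factors are bounded in operator norm. Thus, uniformly in $t$ and $s\le\tau N^2$,
\[
\frac1N\E\norm{W(t+s)-VW(t)V^*}_2^2\le\omega(\tau)+o(1)\,,
\]
where $\omega(\tau)\to0$ as $\tau\to0$.

Divide $[0,TN^2]$ into intervals of length $\tau N^2$, with $T/\tau$ an integer. On each interval, condition on the initial value of $G$ and apply Lemma \ref{th:replica}. Taking $N\to\infty$ and then $\ell\to\infty$, we find that the upper limit in \eqref{eq:oneblock} is at most $C\omega(\tau)$ for $r>0$. For $r<0$ we use $W^*$. The upper limit in \eqref{eq:twoblock} is at most $C(\omega(\tau)+\sqrt{\delta/\tau}+\delta)$. It remains to let $\delta\to0$ and then $\tau\to0$.
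\end{proof}

The next result is the induction step for both theorems. In it we use macroscopic time and abbreviate $Z_n(t;f):=Z_n(G(tN^2/\kappa);f)$.

\begin{proposition}\label{th:step}
Let $n\ge1$. Suppose that for all $k<n$, $t\ge0$ and test functions $f$, the trace $Z_k(t;f)$ converges in probability to a constant $m_k(t;f)$. Define $S_n(t;f)$ from these limits as in \eqref{eq:hier} and \eqref{eq:source}. Then for all modes $f_1,\ldots,f_n$ and all $t\ge0$
\[
\E\Bigl|Z_n(t;f)-\rme^{-\mu t}Z_n(0;f)-\int_0^t\rmd s\,\rme^{-\mu(t-s)}S_n(s;f)\Bigr|\to0\,.
\]
\end{proposition}
\begin{proof}
Set $K_i:=K_{f_i}$ and $\tilde Z:=N^{-1}\Tr(K_1G\cdots K_nG)$. By Lemma \ref{th:corr}, $\tilde Z-Z_n\to0$ uniformly in $G$. In macroscopic time, the drift of $\tilde Z$ is $N/\kappa$ times \eqref{eq:drift}. Since $|y_x(K_i)|\le C/N$, the quadratic variation coming from \eqref{eq:mart} grows at a rate of at most $C/N$.

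The first sum in \eqref{eq:drift} contributes $-\mu\tilde Z+o(1)$, by item 1 of the Lemma. If $n=1$, the second sum contributes $S_1+o(1)$ by item 3, and the third is empty. If $n\ge2$, the second sum contributes $O(1/N)$ by item 2, as $\Gamma_+$ stands between two of the $K_i$.

Consider the third sum. Replacing the $K_l$ inside $W^{ij}$ and $W^{ji}$ by $f_l$ costs $o(1)$, and afterwards Proposition \ref{th:local} applies to these matrices. Define
\[
D_x(W):=\sum_{a,b\in\Lambda_N}\rme^{-\eta(|a-x|+|b-x|)}\,|(W-W_{xx}1)_{ab}|\,.
\]
By \eqref{eq:oneblock} and \eqref{eq:twoblock}, the averages of $D_x(W^{ij})$ and $D_x(W^{ji})$ over space, time and noise tend to zero. The vectors $y,\tilde y$ in \eqref{eq:cross} are orthogonal to $e_x$ and localized as in item 2. Hence the third sum contributes
\begin{align}\label{eq:third}
\frac2\kappa\sum_{i<j}\frac1N\sum_x\Bigl[N^2\gamma\,{\rm Re}\ip{y_x(K_i)}{y_x(K_j)}\,W^{ij}_{xx}W^{ji}_{xx}+O\bigl(D_x(W^{ij})+D_x(W^{ji})\bigr)\Bigr]\,.
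\end{align}

Each $W^{ij}$ contains fewer than $n$ copies of $G$. By assumption, the average of the step function $W^{ij}_{xx}$ over any interval $[\xi,\xi+\delta]$ converges in probability, at each time, to the same average of $w[f_{i+1},\ldots,f_{j-1}]$. By \eqref{eq:twoblock}, the step function is close to these local averages when $\delta$ is small. It therefore converges strongly to $w[f_{i+1},\ldots,f_{j-1}]$, in $L^2$ with respect to space, time and noise. The same applies to $W^{ji}$. Together with the weak convergence in item 4, this shows that \eqref{eq:third} converges to $S_n$ in $L^1$ with respect to time and noise. Applying It\^o's formula to $\rme^{\mu t}\tilde Z(t)$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:dyn}]
We argue by induction on $n$. Since $Z_n(0;f)\to m_n(0;f)$, Proposition \ref{th:step} shows that for modes $Z_n(t;f)$ converges in probability to the solution of \eqref{eq:hier}. By \eqref{eq:Z}, the convergence extends to all test functions, and the limits form a macroscopic state. Uniqueness was noted after \eqref{eq:source}.
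\end{proof}

The proof also covers the isolated chain, $b_L=b_R=0$, if the modes are taken to be $\cos(\pi k\xi)$, $k\ge0$, and $S_1:=0$. The required version of Lemma \ref{th:corr} is given at the end of Appendix \ref{app:hom}. Thus the entanglement generated by unitary noisy dynamics, studied in \cite{SBN}, is universal on the diffusive scale as well.

\begin{proof}[Proof of item 1 of Theorem \ref{th:ness}]
Start from the steady state, and suppose that the claim holds for orders less than $n$. By Lemma \ref{th:stat}, then $S_n(s;f)=\mu\,m_n^*(f)$ for all $s$. Proposition \ref{th:step} at $t=1$ and stationarity give
\[
\E|Z_n(G;f)-m_n^*(f)|\le\rme^{-\mu}\,\E|Z_n(G;f)-m_n^*(f)|+o(1)\,.
\]
As $\mu>0$, the claim follows for modes, and then by approximation for all test functions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{th:ent}]
We have $N^{-1}\Tr G_A^n=Z_n(G;1_A,\ldots,1_A)$, and the eigenvalues lie in $[0,1]$. The convergence statements thus follow by polynomial approximation, using $G=\nu_L+(\nu_R-\nu_L)G^0$ in the steady state. The function $\mathfrak s(\lambda)+2\lambda^2$ is concave, so its trace does not decrease when $G_{A\cup A'}$ is replaced by $G_A\oplus G_{A'}$. Therefore
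\[
\mathcal S(A)+\mathcal S(A')-\mathcal S(A\cup A')\ge4\Tr(1_AG1_{A'}G)\,,
\]
and \eqref{eq:disjoint} gives the limit of the right hand side divided by $N$.
\end{proof}

\section{Loops through fixed sites}\label{sec:loops}

The loop in Theorem \ref{th:ness} equals $\Tr(P_{x_1}G\cdots P_{x_n}G)$. We let the projections spread under $\cT_s$ for a short macroscopic time. They hardly overlap during this time, so the expectation is nearly unchanged, and at the end they have become macroscopic test functions. The following bounds make this precise.

\begin{lemma}\label{th:heat}
Let $z\in\Lambda_N$ and $K(s):=\cT_sP_z$. Let $k(s)$ be the diagonal of $K(s)$, extended by zero to $\Z$. Set $u_x:=|y_x(K)|$ for $1<x<N$, and $u_x:=|Ke_x|$ for $x=1,N$. For $\theta\ge0$ define $\psi_x:=\rme^{\theta|\chi_x-\chi_z|}$. There is $\theta_0>0$ such that for all $s\ge0$ and $\sigma\ge1$:
\begin{enumerate}
\item $\norm{K(s)}\le C(1+s)^{-1/2}$ and $\int_\sigma^{2\sigma}\rmd s\,(\norm{K^{\rm o}}_2^2+|\nabla k|^2)\le C\sigma^{-1/2}$.
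\item $\sum_x\psi_x^2k_x(s)\le C\rme^{C\theta^2s}$ if $\theta\le\theta_0$.
\item $\int_\sigma^{2\sigma}\rmd s\sum_x\psi_xu_x^2\le C\sigma^{-1/2}$ if $\theta=\theta_0\sigma^{-1/2}$. For $\sigma=1$ the integral may be extended to $[0,2]$.
\end{enumerate}
Here $\nabla k_x:=k_{x+1}-k_x$, and $|\cdot|$ is the $\ell^2$ norm.
\end{lemma}
\begin{proof}
For the first item, allow any Hermitian $K(0)$ with $\norm{K(0)}_1\le1$. By \eqref{eq:L},
\[
\partial_s\norm K_2^2\le-2\gamma\norm{K^{\rm o}}_2^2-2b_Lk_1^2-2b_Rk_N^2\,.
\]
Also $\partial_sK_{x+1,x}=-\ci h_{x,x+1}\nabla k_x+\cdots$ and $\partial_sk_x=-\Gamma_{xx}k_x+\cdots$, where the omitted terms are local linear expressions in $K^{\rm o}$. Define
\[
\mathcal H:=\norm K_2^2+\vep_0\sum_{x=1}^{N-1}h_{x,x+1}\nabla k_x\,{\rm Im}\,K_{x+1,x}\,.
\]
For small $\vep_0>0$ this is comparable to $\norm K_2^2$, and by nondegeneracy
\[
\partial_s\mathcal H\le-c\,(\norm{K^{\rm o}}_2^2+|\nabla k|^2)\,.
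\]
Since $\sum_x|k_x|\le1$, Nash's inequality on $\Z$ gives $|k|^6\le C|\nabla k|^2$. As also $\norm{K^{\rm o}}_2\le1$, we get $\partial_s\mathcal H\le-c\mathcal H^3$, and so $\mathcal H\le C(1+s)^{-1/2}$. This proves the integral bound. It also shows that $\cT_s$ maps the trace norm to the Hilbert--Schmidt norm with a bound $C(1+s)^{-1/4}$. The same holds for the adjoint semigroup, so duality and $\cT_s=\cT_{s/2}\cT_{s/2}$ give the bound on $\norm{K(s)}$.

For the second item, let $v_i:=\rme^{\vartheta(\chi_i-\chi_z)}$ with $\vartheta=\pm2\theta$. As $\chi$ is harmonic and has bounded increments, $(\Delta v)_x\le C\theta^2v_x$ on $\Lambda_N$. By \eqref{eq:Kloc} and the Schur test, $\frac12\diag v\le K[v]\le2\diag v$ if $\theta_0$ is small. Then \eqref{eq:LK} gives $\cL K[v]\le C\theta^2K[v]$, and positivity implies $\cT_sK[v]\le\rme^{C\theta^2s}K[v]$. Because the adjoint of $\cT_s$ is its complex conjugate,
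\begin{align}\label{eq:dual}
\sum_xv_xk_x(s)=(\cT_s\diag v)_{zz}
\end{align}
for every real $v$. For the present choice this is at most $4\rme^{C\theta^2s}$. Adding the bounds for the two signs proves item 2.

For the third item, set $\tilde K:=\psi^{1/2}K\psi^{1/2}$. The anti-Hermitian part of $\psi^{1/2}h\psi^{-1/2}$ has norm $O(\theta)$ and zero diagonal. Its contribution to $\partial_s\norm{\tilde K}_2^2$ is thus at most $C\theta\norm{\tilde K^{\rm o}}_2\norm{\tilde K}_2$. Using $\psi\ge1$, we obtain
\[
\partial_s\norm{\tilde K}_2^2\le C\theta^2\norm{\tilde K}_2^2-\gamma\norm{\tilde K^{\rm o}}_2^2-2\Tr(\Gamma\tilde K^2)\le C\theta^2\norm{\tilde K}_2^2-c\sum_x\psi_xu_x^2\,.
\]
Since $K\ge0$, the first two items give
\[
\norm{\tilde K}_2^2\le\norm K\sum_x\psi_x^2k_x\le C(1+s)^{-1/2}\rme^{C\theta^2s}\,.
\]
Integration in time finishes the proof.
\end{proof}

\begin{proof}[Proof of item 2 of Theorem \ref{th:ness}]
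By linearity we may assume $(\nu_L,\nu_R)=(0,1)$. Set $K_i(s):=\cT_sP_{x_i}$, and mark the quantities of Lemma \ref{th:heat} for $z=x_i$ by a superscript $i$. Define
\[
\Phi(s):=\E\Tr\bigl(K_1(s)G\cdots K_n(s)G\bigr)\,,
\]
so that $\Phi(0)$ is the loop expectation. In the steady state, \eqref{eq:drift} has mean zero, and the mean of its first sum is $\Phi'(s)$. Estimating the other two sums by \eqref{eq:cross} and item 1 of the Lemma, we get
\[
|\Phi'(s)|\le C(1+s)^{-(n-2)/2}\sum_{i<j}\sum_xu_x^iu_x^j\,.
\]
For large $N$ we have $|\chi_{x_i}-\chi_{x_j}|\ge cN$, and thus $\psi_x^i\psi_x^j\ge\rme^{c\theta N}$ for all $x$. By item 3 and the Schwarz inequality,
\[
\int_\sigma^{2\sigma}\rmd s\,|\Phi'(s)|\le C\sigma^{-(n-1)/2}\rme^{-cN/\sqrt\sigma}\,,
\]
and the interval $[0,1]$ contributes at most $C\rme^{-cN}$. Fix a small $\vep>0$. Summing over dyadic $\sigma$, we find for large $N$ that
\begin{align}\label{eq:smooth}
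N^{n-1}|\Phi(s)-\Phi(0)|\le C\rme^{-c/\sqrt\vep}\,,\qquad 0\le s\le2\vep N^2\,.
\end{align}

By item 1 there is $s_N\in[\vep N^2,2\vep N^2]$ at which $\norm{K_i^{\rm o}}_2^2+|\nabla k^i|^2\le C(\vep N^2)^{-3/2}$ for all $i$. Then $\norm{NK_i^{\rm o}(s_N)}\to0$. The functions $x/N\mapsto Nk_x^i(s_N)$ are nonnegative, bounded by $C\vep^{-1/2}$, and H\"older continuous uniformly in $N$. Hence every subsequence has a further subsequence along which they converge uniformly to continuous functions $f_i^\vep$. Along it, item 1 of Theorem \ref{th:ness} gives
\begin{align}\label{eq:sub}
N^{n-1}\Phi(s_N)\to m_n^*(f_1^\vep,\ldots,f_n^\vep)\,.
\end{align}

Choose smooth $0\le\varphi_i\le1$ with disjoint supports in $(0,1)$, such that $\varphi_i=1$ near $\xi_i$. Item 2 of the Lemma with $\theta=1/(N\sqrt\vep)$ shows that for every $\delta>0$
\[
\int_{|\xi-\xi_i|\ge\delta}\rmd\xi\,f_i^\vep\le C\rme^{-c\delta/\sqrt\vep}\,.
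\]
By Lemma \ref{th:corr}, $\norm{\cT_s\varphi_i-\varphi_i}\le Cs/N^2+o(1)$, so \eqref{eq:dual} gives $\int\varphi_if_i^\vep=1+O(\vep)$. Thus the measures $\varphi_if_i^\vep\,\rmd\xi$ converge to the unit mass at $\xi_i$ as $\vep\to0$, uniformly over the choices of subsequences.

By \eqref{eq:Z}, replacing every $f_i^\vep$ in \eqref{eq:sub} by $\varphi_if_i^\vep$ costs at most $C\vep^{-(n-1)/2}\rme^{-c/\sqrt\vep}$. After this replacement \eqref{eq:disjoint} applies, and by continuity of $g_n$ the result tends to $g_n(\xi_1,\ldots,\xi_n)$. In view of \eqref{eq:smooth}, this number is the only limit point of $N^{n-1}\Phi(0)$.
\end{proof}

\section{Beyond chains?}\label{sec:outlook}

The identities of Sec.~\ref{sec:split} hold on any graph, and we expect a hierarchy like \eqref{eq:hier} in every dimension $d$. Our proof does not give this. In a box of side $N$, the right hand side of \eqref{eq:hU} would be of order $N^{2d-2}$, while the conclusion concerns $N^d$ sites. The estimate therefore just fails to be useful for $d=2$.

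Two questions remain in one dimension as well. Complex hopping amplitudes can make the network \eqref{eq:K} nonreversible, and Appendix \ref{app:hom} would then have to be modified. Also, it is natural to expect that a single coherence $\sqrt N\,G_{xy}$ is asymptotically Gaussian. Its moments are products of loops with repeated sites, to which the separation argument of Sec.~\ref{sec:loops} does not apply.

\appendix

\section{Homogenization of the renewal kernel}\label{app:hom}

Here we prove Lemma \ref{th:corr}. For bonds $j,l\in\{0,\ldots,N\}$, set $\nabla v_j:=v_{j+1}-v_j$ and
\[
M_{jl}:=\sum_{i\le\min(j,l)}\ \sum_{i'>\max(j,l)}\tilde p_{ii'}\,.
\]
Then $(M\nabla v)_j=\sum_{i\le j<i'}\tilde p_{ii'}(v_{i'}-v_i)$ is the flux through the bond $j$. Hence
\begin{align}\label{eq:flux}
(\Delta v)_i=(M\nabla v)_i-(M\nabla v)_{i-1}\,,\qquad i\in\bar\Lambda_N\,,
\end{align}
where the fluxes with indices $-1$ and $N+1$ are zero. Since $R_t(x,x)=1+O(t)$ and $R_t(x,x+1)=-\ci h_{x,x+1}t+O(t^2)$, we have $\tilde p_{i,i+1}\ge c$ for all $i$. Thus
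\[
\ip{\nabla v}{M\nabla v}=\sum_{i<i'}\tilde p_{ii'}(v_{i'}-v_i)^2\ge c|\nabla v|^2\,,
\]
that is, $M\ge c$. The entries of $M$ decay exponentially, so conjugation by a slowly growing exponential weight is a small perturbation. This gives $|(M^{-1})_{jl}|\le C\rme^{-\eta|j-l|}$.

Define $\chi$ by $\chi_0=0$ and $\nabla\chi=M^{-1}1$. It has bounded increments, and it is harmonic on $\Lambda_N$ by \eqref{eq:flux}. Set $\varsigma_x:=\gamma|y_x(K[\chi])|^2$. By \eqref{eq:Kloc}, this is bounded and depends on $\chi$ only through its increments, with exponentially decaying weights.

The same formulas, with $\Gamma=0$, define $R_t$, $M$, $\nabla\chi$ and $\varsigma$ on $\Z$, and there the last two are stationary ergodic sequences. Let $d_x$ be the distance from $x$ to the ends of the chain. The two generators of $R_t$ differ only near the ends. By Duhamel's formula, the two versions of $R_t(x,y)$ then differ by at most $C\rme^{-\gamma t/8-\eta(d_x+|x-y|)}$. Those of $M_{jl}$ thus differ by at most $C\rme^{-\eta(d_j+|j-l|)}$. By the decay of $M^{-1}$, those of $\nabla\chi_x$ and of $\varsigma_x$ differ by at most $C\rme^{-\eta d_x}$.

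Birkhoff's theorem now shows that, almost surely, the step functions $\nabla\chi$ and $\varsigma$ converge weakly to nonrandom constants. The first is positive, as $\ip1{M^{-1}1}\ge cN$, and we call it $1/\kappa$. This proves the claims about $\chi$.

To identify the second constant, multiply \eqref{eq:lyap} for $v=\chi$ by $K=K[\chi]$ and take the trace. This gives $\sum_ir_i|Ke_i|^2=\sum_ir_i\chi_i\ip{e_i}{Ke_i}$. Then, by \eqref{eq:lap} and \eqref{eq:flux},
\begin{align}\label{eq:einstein}
\sum_ir_i|(K-\chi_i)e_i|^2=-\sum_i\chi_i(\Delta\chi)_i=\ip{\nabla\chi}{M\nabla\chi}=\sum_j\nabla\chi_j\,.
\end{align}
For $x\in\Lambda_N$ we have $K_{xx}=\chi_x$, so the corresponding term on the left is $\varsigma_x$. The two boundary terms are bounded. Hence $\varsigma$ also converges weakly to $1/\kappa$.

Given $f$, define $v$ by $v_0=0$ and
\[
(M\nabla v)_j=\frac\kappa N\bigl(f'(j/N)+\alpha_N\bigr)\,,
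\]
with the constant $\alpha_N$ chosen so that $v_{N+1}=0$. Set $K_f:=K[v]$. By the decay of $M^{-1}$,
\[
N\nabla v_j=\kappa\bigl(f'(j/N)+\alpha_N\bigr)\nabla\chi_j+O(1/N)\,.
\]
Summing over $j$ and using $\int_0^1f'=0$ shows that $\alpha_N\to0$. Therefore $|\nabla v|\le C/N$ pointwise, and $v_x-f(x/N)\to0$ uniformly. Items 1 and 2 now follow from \eqref{eq:Kloc}, \eqref{eq:LK} and \eqref{eq:flux}. Item 3 follows from \eqref{eq:flux}, as \eqref{eq:lap} gives
\[
\Tr(K_f\Gamma_+)=\nu_L(\Delta v)_0+\nu_R(\Delta v)_{N+1}\,.
\]
Finally, by linearity and \eqref{eq:Kloc},
\[
Ny_x(K_f)=\kappa f'(x/N)\,y_x(K[\chi])+o(1)
\]
uniformly in $x$. The step functions in item 4 thus equal $\kappa^2f'\tilde f'\varsigma+o(1)$, and they converge weakly to $\kappa f'\tilde f'$. This completes the proof.

For the isolated chain, one deletes the vertices $0,N+1$ and the bonds $0,N$. One takes $f$ with $f'(0)=f'(1)=0$ and sets $\alpha_N=0$, $v_1=f(0)$. Now $\chi$ fails to be harmonic at $1$ and $N$, which changes only two bounded terms in \eqref{eq:einstein}. Items 1 and 4 and the first bound in item 2 follow as before. No other item is needed for Theorem \ref{th:dyn} when $\Gamma=\Gamma_+=0$.

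\section{Solution of the stationary hierarchy}\label{app:stat}

Here we prove Lemma \ref{th:stat}. Write $w:=F(1-\Theta F)^{-1}$, and let $\tr$ denote the map which identifies words that differ by a cyclic shift. From \eqref{eq:F},
\[
1+aF=(1-\Theta F)^{-1}\,,\qquad1+Fa=(1-F\Theta)^{-1}\,,\qquad w=F+FaF\,,\qquad(F'^{-1})'=a\,.
\]

For cyclic invariance, consider
\[
\mathcal P:=\int_0^1\rmd\xi\,\tr\bigl[\ln F'-\ln(1-\Theta F)\bigr]\,.
\]
Let $\partial_i$ be the derivation which multiplies each word by its degree in $X_i$. Since $\partial_iF$ vanishes at the endpoints, an integration by parts gives
\[
\partial_i\mathcal P=\int_0^1\rmd\xi\,\tr\bigl[w\,\partial_i\Theta+\bigl(a-(F'^{-1})'\bigr)\partial_iF\bigr]=\int_0^1\rmd\xi\,f_i\tr(wX_i)\,.
\]
Compare the coefficients of the cyclic word $X_1\cdots X_n$. On the left the coefficient does not depend on $i$. On the right it is $m_n^*(f_i,f_{i+1},\ldots,f_{i-1})$.

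Next, let the $f_i$ be modes and set $D:=a'-aF'a$. Differentiating $(1+aF)\Theta=a$ and $w=F+FaF$, we find
\[
\Theta'=(1+aF)^{-1}D(1+Fa)^{-1}\,,\qquad w'=(1+Fa)F'(1+aF)+FDF\,.
\]
The first relation implies $FDF=w\Theta'w$. Using also $F''=-F'aF'$, we get
\[
\tr(w'\Theta'-w\Theta'w\Theta')=\tr(F'D)=\tr(F'a'+F''a)=(\tr F'a)'\,.
\]
At the endpoints $\Theta=a=0$ and $w=F$. An integration by parts thus yields
\[
\int_0^1\rmd\xi\,\tr(w\Theta''+w\Theta'w\Theta')=\tr\Theta'(1)\,.
\]
By cyclic invariance, the coefficient of $X_1\cdots X_n$ in this identity is the equation $-\mu\,m_n^*(f)+S_n(f)=0$ for $(\nu_L,\nu_R)=(0,1)$.

Suppose finally that $f_if_j=0$ for $i\ne j$, and discard all words with a repeated letter. Then $a=\Theta$, and $f_1w^*[f_2,\ldots,f_n]$ is $f_1$ times the coefficient of $X_2\cdots X_n$ in $F$. To prove \eqref{eq:disjoint}, it suffices to check that
\[
\tilde F(\xi):=\sum_{k\ge0}\int\rmd\xi_1\cdots\rmd\xi_k\,g_{k+1}(\xi,\xi_1,\ldots,\xi_k)\,\Theta(\xi_1)\cdots\Theta(\xi_k)
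\]
solves $(\tilde F'^{-1})'=\Theta$ with $\tilde F(0)=0$ and $\tilde F(1)=1$. Determine the series $\tilde\Theta$, $Y$ and $Q$ order by order from
\[
\tilde\Theta=Q^{-1}\Theta\,,\qquad Y(u)=\int_u^1\rmd\xi\,\tilde\Theta(\xi)\,,\qquad Q=\int_0^1\rmd u\,(1-Y(u))^{-1}\,.
\]
Expanding the geometric series gives
\[
\int_0^\xi\rmd u\,(1-Y(u))^{-1}=\sum_{k\ge0}\int\rmd\xi_1\cdots\rmd\xi_k\,\min(\xi,\xi_1,\ldots,\xi_k)\,\tilde\Theta(\xi_1)\cdots\tilde\Theta(\xi_k)\,.
\]
Insert \eqref{eq:g} and sort the partitions by the block containing $\xi$. Each gap after an element of this block sums to $Q$, so the right hand side equals $\tilde F(\xi)Q$. This gives the boundary values of $\tilde F$. It also gives $\tilde F'^{-1}=Q(1-Y)$, whose derivative is $Q\tilde\Theta=\Theta$, as required.

\end{document}
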